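# The Tits alternative for Helly groups and injective metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subgroup of a Helly group is virtually abelian or contains a free group of rank two. The same holds for every group acting properly and coboundedly on an injective metric space. We also prove an alternative for arbitrary countable groups of automorphisms of graphs of finite combinatorial dimension. Both results come from a higher-rank version of Gromov's dichotomy for actions on hyperbolic spaces.

## 1. Introduction

A connected graph is *Helly* if every family of pairwise intersecting balls has a common vertex. A *Helly group* is a group acting geometrically on a locally finite Helly graph. A metric space is *injective* if every family of closed balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ has a common point. Every metric space $X$ has an injective hull $E(X)$, whose dimension is the *combinatorial dimension* of $X$. Graphs are identified with their vertex sets, and proper actions are metrically proper.

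### Previous results

Nonpositively curved groups are expected to satisfy the Tits alternative. It is known for:

- cubulated groups (Sageev–Wise [SW]; see Caprace–Sageev [CS] for non-proper actions and Fioravanti [Fi] for median spaces);
- hierarchically hyperbolic groups (Durham–Hagen–Sisto [DHS]);
- Artin groups of type FC (Martin–Przytycki [MP]);
- groups acting geometrically on two-dimensional CAT(0) complexes (Osajda–Przytycki [OP]).

For Helly graphs and groups in general, the best previous results I know are the following.

- Haettel [Ha] proved that an automorphism of a Helly graph of finite combinatorial dimension is elliptic or hyperbolic.
- Haettel and Osajda [HO] proved that a finitely generated group acting on such a graph with unbounded orbits contains a hyperbolic element. Hence torsion subgroups of Helly groups are finite. They describe this problem as a first step towards the Tits alternative.
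- Valiunas [Va] proved that solvable subgroups of Helly groups are finitely generated and virtually abelian.

None of these three results produces free subgroups.

### New results

**Theorem A.** *Let $G$ act properly and coboundedly by isometries on an injective metric space. Then every subgroup of $G$ either is finitely generated and virtually abelian, or contains a free group of rank two that is quasi-isometrically embedded in $G$.*

Helly groups admit such actions [CCGHO, Theorem 6.3]. Theorem A therefore applies to all Helly groups, and so to all Garside groups and weak Garside groups of finite type, which are Helly by [HuO]. To my knowledge the Tits alternative was open for these classes. By [HHP], the theorem also covers hierarchically hyperbolic groups.

For an action with basepoint $o$, call $(a,b)$ a *Schottky pair* if $d(o,w(a,b)o)\ge |w|$ for every reduced word $w$. Such a pair generates a free group with quasi-isometrically embedded orbits. An element $g$ is *hyperbolic* if $\tau(g)=\lim_l d(o,g^lo)/l$ is positive.

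The next theorem extends the elliptic–hyperbolic dichotomy of [Ha] from single automorphisms to groups. It assumes neither properness nor local finiteness.

**Theorem B.** *Let a countable group $H$ act by automorphisms on a connected graph of finite combinatorial dimension. Then either $H$ contains a Schottky pair, or there are a finite-index subgroup $H_0$ and a homomorphism $H_0\to\mathbb Z^d$, $d\ge 0$, such that*

- *every finitely generated subgroup of the kernel has bounded orbits;*
- *every element of $H_0$ outside the kernel is hyperbolic.*

Following Jørgensen and Lang [JL], a metric space is *$(n,\delta)$-hyperbolic* if for every family of points $(z_i)$ indexed by $\{\pm1,\dots,\pm(n+1)\}$ there is a permutation $\alpha\neq-\mathrm{id}$ with
$$\sum_i d(z_i,z_{-i})\le\sum_i d(z_i,z_{\alpha(i)})+2\delta .$$
For $n=1$ this is Gromov hyperbolicity.

**Theorem C.** *Let a countable group $H$ act by isometries on an $(n,\delta)$-hyperbolic space with basepoint $o$, and suppose that $H$ contains no Schottky pair. Then there are a finite-index subgroup $H_0$ and subadditive quasimorphisms $\nu_1,\dots,\nu_k:H_0\to\mathbb R$ with the following properties.*

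1. *$\nu_i(g)\le d(o,go)$ for all $i$ and all $g\in H_0$.*
2. *For every finite $S\subset H_0$ and $\varepsilon>0$ there is $C$ such that, for all $l$ and all $s_1,\dots,s_l\in S$,*
$$d(o,s_l\cdots s_1o)\le C+\sum_{j=1}^l\big(\max_i\nu_i(s_j)+\varepsilon\big).$$

*If $\delta=0$, the $\nu_i$ can be taken to be homomorphisms.*

Applying (1) and (2) to powers of one element shows that $\tau|_{H_0}$ is the maximum of the homogenizations of the $\nu_i$. These play the role of the Busemann quasimorphism in Gromov's classification [Gr].

The Euclidean plane is not $(n,\delta)$-hyperbolic for any $n,\delta$ [JL], and nothing is claimed here about general CAT(0) groups. For those, finiteness of torsion subgroups was recently proved in [HIJKW].

### Method

We treat $N(g)=d(o,go)$ as if it were $\log\|g\|$ for a linear representation, and follow the outline of Tits' proof [Ti]. A sequence of group elements stands for a limit of normalized matrices. The product of two such limits "vanishes" when $N(x)+N(y)-N(xy)\to\infty$.

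Section 3 extracts ping-pong from this vanishing relation alone. The model is the use of limit maps of minimal rank by Goldsheid–Margulis [GM] and Abels–Margulis–Soifer [AMS]. Section 4 treats functions $N$ that behave like finite-dimensional representations. A Helly metric behaves instead like a quadratic space of finite Witt index, which may have infinite dimension. Section 5 handles this through an analogue of the filtration $W\subset W^\perp\subset V$ given by an invariant isotropic subspace. Section 6 proves the three theorems.

These analogies only serve as motivation. The proofs do not use the results of [Ha], [HO] or [Va].

## 2. Gauges

Throughout, $H$ is a countable group. A *gauge* on $H$ is a function $N:H\to\mathbb R$ with $N(1)=0$ and $N(gh)\le N(g)+N(h)$. It may take negative values. It is *symmetric* if $N(g)=N(g^{-1})$ for all $g$.

Put $D(x,y)=N(x)+N(y)-N(xy)$. Subadditivity gives
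$$-N(g^{-1})\le N(gx)-N(x)\le N(g),\quad\text{and likewise for }N(xg)-N(x),\tag{1}$$
$$0\le D(x,y)\le N(x)+N(x^{-1})=D(x,x^{-1}).\tag{2}$$
From $D(w,x)+D(wx,y)=D(x,y)+D(w,xy)$ we get
$$D(wx,y)\ge D(x,y)-D(w,x).\tag{3}$$

A *Schottky pair for $N$* is a pair $a,b\in H$ with $N(w(a,b))\ge|w|$ for all reduced words $w$. If $N$ has no Schottky pair, then neither does any gauge $M\le N$ on any subgroup.

A gauge is *thin* if $D$ is bounded, that is, if it is a quasimorphism.

### Domination

For functions $F,F':H\to\mathbb R$, write $F\preceq F'$ if for every finite $S\subset H$ and every $\varepsilon>0$ there is $C$ such that
$$F(s_l\cdots s_1)\le C+\sum_{j=1}^l(F'(s_j)+\varepsilon)\qquad\text{for all }l\text{ and all }s_j\in S.$$
Every gauge satisfies $N\preceq N$. If $\nu$ is thin and $\chi\le\nu$ is a homomorphism, then $\nu(g)-\chi(g)\le\nu(g)+\nu(g^{-1})$ is bounded, so $\nu\preceq\chi$.

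Call a gauge $N$ *elementary* if, on some finite-index subgroup, there are finitely many thin gauges $\nu_i\le N$ with $N\preceq\max_i\nu_i$. Call it *strongly elementary* if the $\nu_i$ can be taken to be homomorphisms.

**Lemma 2.1.** *The relation $\preceq$ is transitive. Suppose that on a finite-index subgroup $N\preceq\max_jN_j$, for finitely many (strongly) elementary gauges $N_j\le N$. Then $N$ is (strongly) elementary.*

*Proof.* Let $F\preceq F'\preceq F''$. Fix $S$ and $\varepsilon$, and let $C'\ge0$ be the corresponding constant for $F'\preceq F''$. Choose $b$ with $C'+\varepsilon\le b\varepsilon$. Cut a word in $S$ into blocks of length $b$ and fewer than $b$ remaining letters. Apply $F\preceq F'$ with the alphabet $S\cup S^b$, and then $F'\preceq F''$ to each block. This gives the inequality for $F\preceq F''$ with $2\varepsilon$.

For the second assertion, intersect the finite-index subgroups involved, collect all the thin gauges, and use transitivity. ∎

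### Sequences and heights

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Limits in the index $m$, and the phrase "for almost all $m$", refer to $\omega$. Let $H^*$ be the group of all sequences $x=(x(m))_m$ in $H$. It contains $H$ as the constant sequences.

For $g\in H$ and $p\in H^*$ put
$$c(g,p)=\lim_m\,[N(gp(m))-N(p(m))].$$
Then $-N(g^{-1})\le c(g,p)\le N(g)$ and $c(gh,p)=c(g,hp)+c(h,p)$.

Let $A\subset H^*$ be nonempty and invariant under left multiplication by $H$. A *height* on $A$ is a function $v:A\to[0,\infty]$ such that $v(gp)\le v(p)+C_g$, with $C_g<\infty$ independent of $p$. Define
$$N_A(g)=\sup_{p\in A}c(g,p),\qquad N_v(g)=\inf_{T<\infty}\ \sup\{c(g,p):v(p)\ge T\}.$$
The second definition applies when $v$ is unbounded, meaning $\sup v=\infty$. By the cocycle identity, $N_A$ and $N_v$ are gauges, and both are at most $N$. When $v$ is bounded, $N_v$ is to be omitted from all formulas.

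**Lemma 2.2.** *Let $v$ be a height on $A$, and let $M$ be a gauge with $c(g,p)\le M(g)+v(gp)$ for all $g\in H$ and $p\in A$. Then $N_A\preceq\max(M,N_v)$.*

*In particular, if $M\le N$ is a gauge, then $u=N-M$ is a height on $H$, and $N\preceq\max(M,N_u)$.*

*Proof.* If $v$ is bounded, then $N_A\le M+\sup v$ and we are done. Otherwise fix $S$ and $\varepsilon$. Choose $T$ such that $c(s,p)\le N_v(s)+\varepsilon$ whenever $s\in S$ and $v(p)\ge T$.

Given $p\in A$ and a word $s_l\cdots s_1$, put $p_j=s_j\cdots s_1p$. Then
$$c(s_l\cdots s_1,p)=\sum_{j=1}^l c(s_j,p_{j-1}).$$
If all $v(p_j)\ge T$, the $j$th term is at most $N_v(s_j)+\varepsilon$. Otherwise let $i$ be the last index with $v(p_i)<T$. The first $i$ terms sum to $c(s_i\cdots s_1,p)\le T+\sum_{j\le i}M(s_j)$. The next term is bounded in terms of $S$. Each later term is at most $N_v(s_j)+\varepsilon$. These bounds are uniform in $p$, which proves the first assertion.

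For the second, note that $N_H=N$, that $u(gz)\le u(z)+N(g)+M(g^{-1})$, and that
$$c(g,z)=M(gz)-M(z)+u(gz)-u(z)\le M(g)+u(gz).\qquad∎$$

### Extremal functions

We need Dress's retraction onto the injective hull ([Dr]; see [La, Proposition 3.1]) for kernels that need not be metrics.

Let $A$ be a nonempty set and let $K:A\times A\to[-\infty,\infty)$ be symmetric. Assume that for each $p$ some $K(p,q)$ is finite. Let $\mathcal D$ be the set of functions $\phi:A\to\mathbb R$ with $\phi(p)+\phi(q)\ge K(p,q)$ for all $p,q$. For $\phi\in\mathcal D$ put
$$\phi^*(p)=\sup_q\,[K(p,q)-\phi(q)].$$
Then $-\infty<\phi^*\le\phi$. Call $\phi$ *extremal* if $\phi^*=\phi$. For extremal $\psi,\psi'$ we have
$$\|\psi-\psi'\|_\infty=\sup_{p,q}\,[K(p,q)-\psi(p)-\psi'(q)],\tag{4}$$
since the right side equals both $\sup(\psi'-\psi)$ and $\sup(\psi-\psi')$.

**Lemma 2.3.** *There is a map $\pi:\mathcal D\to\mathcal D$, $1$-Lipschitz for the possibly infinite sup distance, such that $\pi\phi$ is extremal and $\pi\phi\le\phi$.*

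*Suppose that a permutation $g$ of $A$ and a function $e:A\to\mathbb R$ satisfy $K(gp,gq)=K(p,q)-e(p)-e(q)$. Then $\pi$ commutes with the isometry of $\mathcal D$ given by $(g\phi)(gp)=\phi(p)-e(p)$.*

*Proof.* Put $Q\phi=(\phi+\phi^*)/2$. Since $\phi(p)+\phi^*(q)\ge K(p,q)$, we have $Q\phi\in\mathcal D$. The sequence $Q^j\phi$ decreases, and $Q^j\phi\ge(Q^j\phi)^*\ge\phi^*$. Let $\pi\phi\in\mathcal D$ be its pointwise limit. Then
$$(\pi\phi)^*\ge(Q^j\phi)^*=2Q^{j+1}\phi-Q^j\phi\longrightarrow\pi\phi,$$
so $\pi\phi$ is extremal. The map $\phi\mapsto\phi^*$ is $1$-Lipschitz and commutes with $g$. Hence the same is true of $Q$ and $\pi$. ∎

## 3. Ping-pong and general position

Fix a gauge $N$. For $x,y\in H^*$ write
$$x\perp y\quad\Longleftrightarrow\quad\lim_m D(x(m),y(m))=\infty .$$
This relation need not be symmetric. By (1), for $f\in H$,
$$fx\perp y\iff x\perp y\iff x\perp yf,\qquad xf\perp y\iff x\perp fy.$$
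For $Y\subset H^*$ put ${}^\perp Y=\{x:x\perp y\text{ for all }y\in Y\}$, and define $Y^\perp$ similarly. By (3),
$$x\in{}^\perp Y\ \text{ and }\ w\not\perp x\quad\Longrightarrow\quad wx\in{}^\perp Y.\tag{5}$$

An *atom* is a nonempty set $P={}^\perp Y$, with $Y$ finite and nonempty, such that for each $y\in H^*$ either all or none of the elements $x\in P$ satisfy $x\perp y$. If $P={}^\perp Y$ is an atom and $f\in H$, then $fP=P$, and $Pf^{-1}={}^\perp(fY)$ is an atom.

**Lemma 3.1 (ping-pong).** *Let $P$ be an atom, $g\in P$ and $f\in H$. Suppose that $g^{-1}\not\perp fg$ and $g^{-1}\not\perp f^{-1}g$, and put $a=g^{-1}fg$.*

1. *Both $a$ and $a^{-1}$ lie in $P$.*
2. *Suppose that $f_1,\dots,f_4\in H$ satisfy $a^{\pm1}\not\perp f_i^{-1}f_ja^{\pm1}$ for all $i\ne j$ and all choices of signs. Then $N$ has a Schottky pair.*

*Proof.* We have $g^{-1}f^{\pm1}\not\perp g$, so the first assertion follows from (5). Since $g\perp y$ for some $y$, inequality (2) gives $N(g(m))+N(g(m)^{-1})\to\infty$. Together with $g^{-1}f^{\pm1}\not\perp g$, this yields $N(a(m)^{\pm1})\to\infty$.

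Consider the four letters
$$f_1af_2^{-1},\qquad f_2a^{-1}f_1^{-1},\qquad f_3af_4^{-1},\qquad f_4a^{-1}f_3^{-1}.$$
Each letter $b$ lies in an atom ${}^\perp Y_b$. By hypothesis, $b\not\perp b'$ whenever $bb'$ is a reduced word. For such a pair put
$$\rho_{b,b'}(m)=\sup_{x\in H}\ \min_{y\in Y_b\cup\{b'\}}D(x,y(m)).$$
The limit of $\rho_{b,b'}(m)$ is finite. Otherwise there would be $x\in{}^\perp Y_b$ with $x\perp b'$. This is impossible, because the atom ${}^\perp Y_b$ contains $b$ and $b\not\perp b'$.

Choose $r$ larger than these twelve limits. Then fix $m$ such that, for all letters $b$, all reduced words $bb'$ and all $y\in Y_b$,
$$\rho_{b,b'}(m)<r,\qquad D(b(m),y(m))>2r,\qquad N(b(m))\ge r+1.$$

Suppose that $w\in H$ satisfies $D(w,b(m))\le r$. By (3), $D(wb(m),y(m))>r$ for all $y\in Y_b$. Since $\rho_{b,b'}(m)<r$, it follows that $D(wb(m),b'(m))<r$ whenever $bb'$ is reduced.

By induction, starting from $w=1$, every reduced word $b_1\cdots b_l$ satisfies
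$$D\big(b_1(m)\cdots b_{j-1}(m),\,b_j(m)\big)\le r\qquad(1\le j\le l).$$
Hence $N(b_1(m)\cdots b_l(m))\ge\sum_j(N(b_j(m))-r)\ge l$. ∎

To find the elements $f$ and $f_i$ we use a finitely additive form of Furstenberg's argument that stationary measures vanish on proper subspaces [Fu]. Fix a symmetric probability measure $\mu$ on $H$ with full support. For $Z\subset H$ put
$$\sigma(Z)=\lim_m\frac1m\sum_{j=1}^m\mu^{*j}(Z).$$
This is a finitely additive probability measure. It is invariant under inversion and satisfies $\sigma(Z)=\sum_g\mu(g)\sigma(g^{-1}Z)$. For $y\in H^*$ and $V\subset H^*$ put $\sigma_y(V)=\sigma\{f\in H:fy\in V\}$.

**Lemma 3.2.** *Let $\mathcal L$ be a family of subsets of $H^*$ that is invariant under left multiplication by $H$, is closed under pairwise intersection, and has no infinite strictly descending chain. If $V\in\mathcal L$ and $\sigma_y(V)>0$, then $V$ contains an orbit $H_0y'$ of a finite-index subgroup $H_0\le H$.*

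*Proof.* Choose $W\subset V$ minimal among the members of $\mathcal L$ of positive measure. The identity
$$\sigma_y(U)=\sum_g\mu(g)\,\sigma_y(g^{-1}U)$$
shows that translates of null sets are null. So all translates of $W$ are minimal of positive measure, and distinct translates have null intersection.

Hence only finitely many translates have measure at least $\sigma_y(W)$, and some translate has maximal measure. The identity, applied to that translate, shows that all translates have the same measure. There are therefore finitely many of them. Let $H_0$ be the stabilizer of $W$, and take any $y'\in W$. ∎

## 4. Gauges of finite rank

Let $L\ge0$. An *$L$-pattern of size $k$* for $N$ consists of *rows* $a_1,\dots,a_k\in H$ with real weights $s_i$, and *columns* $b_1,\dots,b_k\in H$ with real weights $t_j$, such that
$$N(a_ib_i)>s_i+t_i,\qquad N(a_ib_j)<s_i+t_j-L\quad(i\ne j).$$
The *rank* of $N$ is the supremum of the $k$ for which $L$-patterns of size $k$ exist for every $L$. This is a coarse version of the tropical rank [DSS] of the matrix $(N(ab))_{a,b}$.

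We will use the following direct consequence of the definition of $N_v$. Given an $L$-pattern for $N_v$, there are $p_1,\dots,p_k\in A$ of arbitrarily large height with
$$c(a_ib_i,p_i)>s_i+t_i,\qquad c(a_ib_j,p_j)<s_i+t_j-L\quad(i\neq j).\tag{6}$$

**Lemma 4.1.** *If $N$ has finite rank, then neither the sets ${}^\perp Y$ nor the sets $Y^\perp$ contain an infinite strictly descending chain.*

*Proof.* Suppose that ${}^\perp Y_1\supsetneq\dots\supsetneq{}^\perp Y_{k+1}$. Choose $x_i\in{}^\perp Y_i$ and $y_i\in Y_{i+1}$ with $x_i\not\perp y_i$. Then $x_i\perp y_j$ for $i>j$.

Take $C$ larger than all the limits of $D(x_i(m),y_i(m))$. Given $L$, take $R>L+C$, and put
$$s_i=N(x_i(m))-iR-C,\qquad t_j=N(y_j(m))+jR.$$
Then
$$N(x_i(m)y_j(m))-s_i-t_j=-D(x_i(m),y_j(m))+(i-j)R+C.$$
For almost all $m$ this gives an $L$-pattern. So $k$ is at most the rank. The argument for the sets $Y^\perp$ is the same with rows and columns exchanged. ∎

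The next lemma is needed only for Theorem B and the last assertion of Theorem C.

**Lemma 4.2.** *Let $\nu$ be a thin gauge whose $0$-patterns have size at most $r$. Then there is a homomorphism $\chi\le\nu$.*

*Proof.* The gauges $M\le\nu$ with no $0$-pattern of size $r+1$ form a nonempty compact set for pointwise convergence. Choose one that minimizes the lower semicontinuous quantity
$$\Theta=\sup_g\,[M(g)+M(g^{-1})]\in[0,\infty).$$
If $\Theta=0$, then $M$ is a homomorphism by (2). Suppose that $\Theta>0$.

Let $\mathcal T$ be the set of functions on $H$ of the form $x\mapsto\max_j[M(xy_j)-t_j]$, with finitely many terms. It is closed under finite maxima, addition of constants and right translation. Each $\phi\in\mathcal T$ satisfies $\phi(x)-\phi(x')\le M(xx'^{-1})$. Writing $\operatorname{osc}=\sup-\inf$, we get $\operatorname{osc}(\phi-\phi')\le\Theta$ for all $\phi,\phi'\in\mathcal T$.

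Call $\phi_1,\dots,\phi_k\in\mathcal T$ *independent* if there are *witnesses* $x_1,\dots,x_k$ with $\phi_i(x_i)>\phi_j(x_i)$ for $j\ne i$. Replacing each $\phi_i$ by a term that attains its value at $x_i$ gives a $0$-pattern. So $k\le r$.

Fix an independent family of maximal size, with witnesses $x_i$, and put $\phi=\max_i\phi_i$. Choose $0<\varepsilon\le\Theta$ with $\phi_i(x_i)\ge\phi_j(x_i)+\varepsilon$ for $j\ne i$. Let $\phi'\in\mathcal T$.

*For every choice of witnesses, $\phi'-\phi$ attains its supremum at a witness.* Otherwise, after adding a constant, $\phi'$ would be below $\phi$ at all the witnesses and above $\phi$ somewhere else. It would then enlarge the independent family.

*We have $\operatorname{osc}(\phi-\phi')\le\Theta-\varepsilon$.* Fix $x\in H$. We must bound $\kappa=(\phi-\phi')(x)+\sup(\phi'-\phi)$, and we may assume $\kappa>0$. There are indices $i\neq j$ such that $\phi_j(x)=\phi(x)$ and the supremum is attained at $x_i$. Indeed, if several $j$ satisfy $\phi_j(x)=\phi(x)$, this follows at once from the previous paragraph. If only one does, use $x$ as a witness in place of $x_j$; the supremum is not attained at $x$, because $\kappa>0$.

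The function $\tilde\phi=\max(\phi,\phi_j+\varepsilon)\in\mathcal T$ satisfies $\tilde\phi(x)=\phi(x)+\varepsilon$ and $\tilde\phi(x_i)=\phi(x_i)$. Hence $\kappa+\varepsilon\le\operatorname{osc}(\tilde\phi-\phi')\le\Theta$, as claimed.

Now consider the gauge $M'(g)=\sup_x[\phi(gx)-\phi(x)]\le M(g)$. Applying the last estimate to the functions $\phi'(z)=\phi(zx^{-1}x')$ gives
$$M'(g)+M'(g^{-1})=\sup_{x,x'}\,[\phi(gx)-\phi(x)-\phi(gx')+\phi(x')]\le\Theta-\varepsilon .$$
Given a $0$-pattern for $M'$, choose $z_j$ with $\phi(a_jb_jz_j)-\phi(z_j)>s_j+t_j$. The functions $x\mapsto\phi(xb_jz_j)-\phi(z_j)-t_j$ are independent, with witnesses $a_j$. So the pattern has size at most $r$. Thus $M'$ contradicts the choice of $M$. ∎

**Proposition 4.3.** *A gauge $N$ of finite rank with no Schottky pair is elementary. If its $0$-patterns have bounded size, it is strongly elementary.*

*Proof.* We argue by induction on the rank, for all countable groups at once. If $N$ is thin, the first assertion is trivial and the second follows from Lemma 4.2. Assume that $N$ is not thin.

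**Step 1. There are $x,y\in H^*$ and a finite-index subgroup $H_0$ with $x\perp fy$ for all $f\in H_0$.**

Suppose not. Apply Lemma 3.2 to the sets $Y^\perp$, using Lemma 4.1. It shows that $\{f\in H:x\perp fy\}$ is $\sigma$-null for all $x,y\in H^*$. By inversion invariance, so is $\{f:x\perp f^{-1}y\}$.

Since $N$ is not thin, some set ${}^\perp\{y\}$ is nonempty. By Lemma 4.1 there is a minimal nonempty set $P={}^\perp Y$ with $Y$ finite and nonempty. By minimality, $P$ is an atom.

Take $g\in P$. Choose $f,f_1,f_2,f_3,f_4$ in turn so as to satisfy the hypotheses of Lemma 3.1. This is possible, because each choice has to avoid only finitely many null sets. We obtain a Schottky pair, a contradiction.

**Step 2. Reduction of the rank.**

Multiplying $x(m)$ on the left and $y(m)$ on the right by elements of a fixed finite set preserves the conclusion of Step 1. So we may take $x,y\in H_0^*$. Restriction to a subgroup does not increase the rank, so we may assume $H=H_0$. Define
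$$M(g)=\sup_{f\in H}\ \lim_m\,[N(x(m)fg)-N(x(m)f)].$$
This is a gauge, and $M\le N$. With $u=N-M$, Lemma 2.2 gives $N\preceq\max(M,N_u)$.

We claim that, for every $L\ge0$, an $L$-pattern $(a_i,s_i,b_j,t_j)$ of size $k$ for $M$ or for $N_u$ yields an $L$-pattern of size $k+1$ for $N$. Both assertions then follow from the induction hypothesis and Lemma 2.1.

*A pattern for $M$.* Choose $f_i\in H$ with
$$\lim_m\,[N(x(m)f_ia_ib_i)-N(x(m)f_i)]>s_i+t_i,$$
and choose $R$ with $N(b_j)<R+t_j-L$ for all $j$. Take

- the rows $x(m)f_ia_i$ with weights $s_i+N(x(m)f_i)$, and a new row $1$ with weight $R$;
- the columns $b_j$ with weights $t_j$, and a new column $y(m)$ with weight $N(y(m))-R-1$.

For almost all $m$ this is an $L$-pattern for $N$. The inequalities between old rows and the new column hold because $x\perp f_ia_iy$. The others follow from the choices made and the definition of $M$.

*A pattern for $N_u$.* Choose $R$ with $N(a_i)<s_i+R-L$ for all $i$. Choose $p_j\in H$ as in (6), with $u(p_j)>M(b_j)-t_j+R+1+L$. Take

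- the rows $a_i$ with weights $s_i$, and a new row $x(m)$ with weight $N(x(m))-R-1$;
- the columns $b_jp_j$ with weights $t_j+N(p_j)$, and a new column $1$ with weight $R$.

Only the inequalities between the new row and the old columns need checking. They hold for almost all $m$, because
$$\lim_m\,[N(x(m)b_jp_j)-N(x(m))]\le M(b_j)+N(p_j)-u(p_j)<t_j+N(p_j)-R-1-L.\qquad∎$$

## 5. Symmetric gauges of finite index

An *$L$-cross of size $k$* in a pseudometric space consists of points $z_i$ and real weights $t_i$, indexed by $\{\pm1,\dots,\pm k\}$, such that
$$d(z_i,z_{-i})>t_i+t_{-i},\qquad d(z_i,z_j)<t_i+t_j-L\quad(j\ne-i).$$
The second condition includes the case $j=i$.

In this section $N$ is a symmetric gauge, so $d(g,h)=N(g^{-1}h)$ is a left-invariant pseudometric on $H$. The *index* of $N$ is the supremum of the $k\ge0$ for which $(H,d)$ has $L$-crosses of size $k$ for every $L$.

**Theorem 5.1.** *A symmetric gauge of finite index with no Schottky pair is elementary. If its $0$-crosses have bounded size, it is strongly elementary.*

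For $p,q\in H^*$ put
$$\langle p,q\rangle=\lim_m\,[d(p(m),q(m))-N(p(m))-N(q(m))]\in[-\infty,0].$$
This pairing is symmetric, and for $g\in H$ it satisfies
$$\langle gp,gq\rangle=\langle p,q\rangle-c(g,p)-c(g,q).\tag{7}$$

Write $p\sim q$, and say that $p$ and $q$ are *related*, if $\langle p,q\rangle=-\infty$. Equivalently, $p^{-1}\perp q$. This relation is symmetric and $H$-invariant. Nothing is related to $1$. If $p\sim q$, then $N(p(m))\to\infty$, and hence $p\sim p$.

Let $Y^\sim$ be the set of elements related to every element of $Y$. Call $Y$ *isotropic* if $Y\subset Y^\sim$.

A *ladder of length $k$* consists of $p_1,\dots,p_k$ and $q_1,\dots,q_k$ in $H^*$ such that $\{p_1,\dots,p_k\}$ is isotropic, $p_i\not\sim q_i$ for all $i$, and $p_i\sim q_j$ for $i>j$.

**Lemma 5.2.** *The length of a ladder is at most the index of $N$.*

*Proof.* Take $C>\max_i(-\langle p_i,q_i\rangle)$. Given $L$, take $R>L+C$. For $1\le i\le k$ put
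$$z_i=p_i(m),\quad t_i=N(z_i)-iR-C,\qquad z_{-i}=q_i(m),\quad t_{-i}=N(z_{-i})+iR.$$
For positive $i,j$, the distance between two of these points minus the sum of their weights has the following limit:

| Pair | Limit |
|---|---|
| $z_i,\ z_j$ | $-\infty$ |
| $z_{-i},\ z_{-j}$ | at most $-2R$ |
| $z_i,\ z_{-j}$ | $\langle p_i,q_j\rangle+(i-j)R+C$ |

The last entry is positive if $i=j$, less than $-L$ if $i<j$, and $-\infty$ if $i>j$. So we have an $L$-cross for almost all $m$. ∎

**Proposition 5.3.** *Let $N$ be unbounded, of finite index, and without Schottky pairs. Then some finite-index subgroup of $H$ has an isotropic orbit in $H^*$.*

*Proof.* Suppose not. We verify the hypotheses of Lemma 3.1.

**An atom.** Since $N$ is unbounded, there is a ladder of length one, with $q_1=1$. Take a ladder of maximal length $k$, and put
$$Y=\{p_1,\dots,p_k,q_1,\dots,q_{k-1}\},\qquad p=p_k\in Y^\sim.$$
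We claim that every $p'\in Y^\sim$ is related to exactly the same elements as $p$. Otherwise, label $p$ and $p'$ as $r,r'$ in such a way that $r\not\sim q$ and $r'\sim q$ for some $q$. Then
$$(p_1,\dots,p_{k-1},r,r'),\qquad(q_1,\dots,q_{k-1},q,1)$$
is a longer ladder, a contradiction. It follows that $P={}^\perp Y=(Y^\sim)^{-1}$ is an atom. It contains $g=p^{-1}$.

The orbit $Hg$ is not isotropic, so $g\not\sim fg$ for some $f\in H$. By symmetry and invariance, also $g\not\sim f^{-1}g$. By the first part of Lemma 3.1, $a=g^{-1}fg$ and $a^{-1}$ both lie in $P$. Hence both lie in $Y^\sim$, and so both are related to exactly the same elements as $p$.

It now suffices to find four pairwise unrelated elements $f_1p,\dots,f_4p$ of $Hp$. Indeed, we then have $f_ia^{\pm1}\not\sim f_ja^{\pm1}$ for $i\ne j$. This is the remaining hypothesis of Lemma 3.1, which gives a Schottky pair and hence a contradiction.

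**Four unrelated translates.** Let $\mathcal L$ be the family of isotropic sets of the form $Z^\sim$, for arbitrary $Z\subset H^*$. It is invariant and closed under intersection.

Chains in $\mathcal L$ have bounded length. To see this, let $Z_1^\sim\supsetneq\dots\supsetneq Z_{l+1}^\sim$ be a chain in $\mathcal L$. Choosing $p_i'\in Z_i^\sim$ and $q_i'\in Z_{i+1}$ with $p_i'\not\sim q_i'$ gives a ladder of length $l$. By Lemma 3.2 and our supposition, every member of $\mathcal L$ is therefore $\sigma_p$-null.

If $Q$ is isotropic, put $\overline Q=(Q^\sim)^\sim$. Then $Q\subset\overline Q\subset Q^\sim$, so $\overline Q$ is isotropic and belongs to $\mathcal L$.

Suppose that $Hp$ has no four pairwise unrelated elements. Starting from $Q_0=\emptyset$, we construct finite isotropic sets $Q_j\subset Hp$ with $\sigma_p(Q_j^\sim)>0$. Given $Q_j$, the set
$$U=(Hp\cap Q_j^\sim)\setminus\overline{Q_j}$$
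has positive measure. A maximal subset of pairwise unrelated elements of $U$ has at most three members. Every element of $U$ is related to one of them; here we use that each element of $Hp$ is related to itself. So some $r\in U$ satisfies $\sigma_p(U\cap\{r\}^\sim)>0$. Put $Q_{j+1}=Q_j\cup\{r\}$.

The sets $\overline{Q_j}$ form an infinite strictly increasing chain in $\mathcal L$, which is impossible. So the four translates exist. ∎

**Lemma 5.4.** *Let $v$ be an unbounded height on an invariant set $A\subset H^*$, with $\langle p,q\rangle\le-v(p)-v(q)$ for all $p,q\in A$. Then every $L$-pattern for $N_v$ yields an $L$-cross of the same size for $N$.*

*Proof.* Choose $R$ with $d(a_i^{-1},a_j^{-1})<s_i+s_j+2R-L$ for all $i,j$. Choose $p_j\in A$ as in (6). Give the point $z_{-i}=a_i^{-1}$ the weight $s_i+R$. Give the point $z_j=b_jp_j(m)$ the weight $t_j+N(p_j(m))-R$.

The inequalities for the pairs $z_{-i},z_{-j}$ hold by the choice of $R$. Those for the pairs $z_{-i},z_j$ hold for almost all $m$ by (6). For the pair $z_i,z_j$, the distance minus the sum of the weights tends to
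$$\langle b_ip_i,b_jp_j\rangle+c(b_i,p_i)+c(b_j,p_j)-t_i-t_j+2R.$$
This is less than $-L$ if the heights of the $p_j$, and hence those of the $b_jp_j$, were chosen large enough. ∎

*Proof of Theorem 5.1.* We argue by induction on the index, for all countable groups at once. If $N$ is bounded, then $0\le N\preceq0$, and $N$ is strongly elementary.

Otherwise Proposition 5.3 gives an isotropic orbit $H_0w$, with $H_0$ of finite index. Multiplying $w(m)$ on the right by elements of a finite set, we may take $w\in H_0^*$. So we may assume $H=H_0$. We will dominate $N$ by three gauges $N_1,N_2,N_3\le N$.

**The first gauge.** Put $N_1(g)=N_{Hw}(g^{-1})$. Apply Lemma 5.4 to $Hw$ with the constant height $\infty$. Inverting all elements and exchanging rows and columns turns patterns for $N_1$ into patterns for $N_{Hw}$. Hence:

(a) Every $L$-pattern for $N_1$ yields an $L$-cross of the same size for $N$.

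Put $u=N-N_1$. For $z\in H$,
$$\lim_m\,[d(z,w(m))-N(w(m))]=c(z^{-1},w)\le N_1(z)=N(z)-u(z).\tag{8}$$
If $u$ is bounded, then $N\preceq N_1$, and we conclude by (a), Proposition 4.3 and Lemma 2.1. Otherwise the invariant set
$$A=\{p\in H^*:\lim_m u(p(m))=\infty\}$$
is nonempty. We have $N_u=N_A$, as one sees by choosing sequences that realize the upper limit defining $N_u(g)$. So Lemma 2.2 gives
$$N\preceq\max(N_1,N_A).\tag{9}$$

**The second gauge.** Let $A'$ be the invariant set of those $p\in A$ for which $\langle p,q\rangle$ is finite for some $q\in A$. Any such $q$ also lies in $A'$. If $A'$ is empty, put $N_2=0$.

Otherwise apply Lemma 2.3 to the kernel $\langle\cdot,\cdot\rangle$ on $A'$. By (7), $H$ acts isometrically on $\mathcal D$ by
$$(g\phi)(gp)=\phi(p)-c(g,p),$$
and this action commutes with $\pi$. The zero function lies in $\mathcal D$. Put
$$\psi=\pi(0)\le0,\qquad N_2(g)=\|g\psi-\psi\|_\infty\le\sup_p|c(g,p)|\le N(g).$$
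Then $N_2$ is a symmetric gauge. We claim:

(b) Every $L$-cross of size $k$ for $N_2$ yields an $L$-cross of size $k+1$ for $N$.

Let $(g_i,t_i)$ be such a cross. The functions $\psi_i=g_i\psi$ are extremal. By (4), we can choose $p_i,p_{-i}\in A'$ for $1\le i\le k$ such that the numbers $r_i=t_i+\psi_i(p_i)$ satisfy
$$\langle p_i,p_{-i}\rangle>r_i+r_{-i}.$$
Again by (4),
$$\langle p_i,p_j\rangle<r_i+r_j-L\qquad(j\ne-i).$$
We now make three choices, in this order.

First choose $R>L$ with $R+r_i>L$ for all $i$.

Next choose $m$ such that the points $z_i=p_i(m)$, with weights $r_i+N(z_i)$, form an $L$-cross for $N$, and such that $u(z_i)>R+1+L-r_i$ for all $i$. This is possible because $p_i\in A$.

Finally, using (8) and the fact that $N(w(m'))\to\infty$, choose $m'$ such that $z=w(m')$ satisfies $N(z)>R+1+L$ and
$$d(z_i,z)-N(z)<N(z_i)+r_i-R-1-L\qquad\text{for all }i.$$

Add to the cross the opposite pair formed by $z$, with weight $N(z)-R-1$, and by $1$, with weight $R$. The three choices give all the inequalities of an $L$-cross of size $k+1$. This proves (b).

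**The third gauge.** Define $v=-\psi$ on $A'$ and $v=\infty$ on $A\setminus A'$. For $p\in A'$,
$$|\psi(p)-c(g,p)-\psi(gp)|\le N_2(g).$$
Hence $v(gp)\le v(p)+2N(g)$ and $c(g,p)\le N_2(g)+v(gp)$. Both inequalities hold trivially on $A\setminus A'$. So $v$ is a height on $A$. With $N_3=N_v$, omitted if $v$ is bounded, Lemma 2.2 gives
$$N_A\preceq\max(N_2,N_3).\tag{10}$$
Since $\psi\in\mathcal D$, and by the definition of $A'$, we have $\langle p,q\rangle\le-v(p)-v(q)$ on $A$. So Lemma 5.4 gives:

(c) Every $L$-pattern for $N_3$ yields an $L$-cross of the same size for $N$.

**Conclusion.** None of $N_1,N_2,N_3$ has a Schottky pair. By (a) and (c), the gauges $N_1$ and $N_3$ have finite rank, so they are elementary by Proposition 4.3. The gauge $N_2$ is zero or, by (b), has smaller index than $N$. So it is elementary by induction. By (10), (9) and Lemma 2.1, $N$ is elementary.

Statements (a), (b) and (c) also hold for $L=0$. If the $0$-crosses of $N$ have bounded size, the same argument therefore shows that $N$ is strongly elementary. ∎

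## 6. Proofs of the main theorems

For an isometric action with basepoint $o$, the function $N(g)=d(o,go)$ is a symmetric gauge. The orbit map sends crosses for $N$ to crosses in the space.

### Proof of Theorem C

An $(n,\delta)$-hyperbolic space has no $\delta$-cross of size $n+1$. Indeed, a permutation $\alpha\ne-\mathrm{id}$ differs from $-\mathrm{id}$ in at least two places. For such a cross the weights cancel in the difference of the two sums, giving
$$\sum_id(z_i,z_{-i})-\sum_id(z_i,z_{\alpha(i)})>2\delta$$
for every $\alpha\ne-\mathrm{id}$. So $N$ has index at most $n$. If $\delta=0$, its $0$-crosses have size at most $n$. Apply Theorem 5.1. ∎

### Two lemmas on injective spaces

We use the standard description of the injective hull [La, §3]. The space $E(X)$ consists of the extremal functions for the kernel $d$ on $X$, with the sup metric. Isometries of $X$ act on it, and it embeds isometrically in every injective space containing $X$. The first lemma is close to [JL, Theorem 1.1].

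**Lemma 6.1.** *If an injective space contains an $L$-cross of size $k$ with $L>0$, then it contains an isometric copy of $([-L/2,L/2]^k,\|\cdot\|_\infty)$.*

*Proof.* Increase the weights until $d(z_i,z_{-i})=t_i+t_{-i}$ for all $i$. The other inequalities persist.

The points are distinct. Indeed, $t_i>L/2$ gives $z_i\ne z_{-i}$, and $z_i=z_j$ with $j\ne\pm i$ would give both $t_i<t_j$ and $t_j<t_i$.

Let $Z$ be the set of these points. For $\xi\in[-L/2,L/2]^k$ put $\phi_\xi(z_{\pm i})=t_{\pm i}\pm\xi_i$. Then $\phi_\xi(z_i)+\phi_\xi(z_j)\ge d(z_i,z_j)$, with equality for $j=-i$. So $\phi_\xi$ is extremal, and $\xi\mapsto\phi_\xi$ embeds the cube isometrically in $E(Z)$. ∎

**Lemma 6.2.** *Let $H_0$ act on an injective space $E$. Let $\chi=(\chi_1,\dots,\chi_k):H_0\to\mathbb R^k$ be a homomorphism with $\chi_i\le N$ and $N\preceq\max_i\chi_i$. Suppose that there is $\varepsilon_0>0$ with the following property:*

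$(*)$ *If $S\subset H_0$ is finite and some $x\in E$ satisfies $d(x,sx)<\varepsilon_0$ for all $s\in S$, then $\langle S\rangle$ has bounded orbits.*

*Then $\chi(H_0)\cong\mathbb Z^d$ for some $d$, finitely generated subgroups of $\ker\chi$ have bounded orbits, and elements outside $\ker\chi$ are hyperbolic.*

*Proof.* Since $N$ is symmetric, $\|\chi(g)\|_\infty\le N(g)$. Hence $\tau(g)\ge\|\chi(g)\|_\infty$, which proves the last assertion.

Let $S$ be a finite symmetric set with $\max_{s\in S}\|\chi(s)\|_\infty<\lambda<\varepsilon_0$, and let $\Gamma=\langle S\rangle$. We show that $\Gamma$ has bounded orbits. By domination, $N(g)\le C+\lambda|g|_S$ on $\Gamma$. As in the Rota–Strang construction of almost extremal norms, put
$$\phi(y)=\sup_{g\in\Gamma}\,[d(y,go)-\lambda|g|_S]\qquad(y\in E).$$
Then $d(\cdot,o)\le\phi\le d(\cdot,o)+C$, and $\|s\phi-\phi\|_\infty\le\lambda$ for $s\in S$.

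Apply Lemma 2.3 to the kernel $d$ on $E$. The extremal function $\psi=\pi\phi$ also satisfies $\|s\psi-\psi\|_\infty\le\lambda$. By injectivity, the balls $B(y,\psi(y))$ have a common point $x$. Thus $d(x,\cdot)\le\psi$, and extremality forces equality. So $d(x,sx)\le\lambda$ for all $s\in S$, and $\Gamma$ has bounded orbits by $(*)$.

This applies to every finite symmetric subset of $\ker\chi$. It also shows that if $\|\chi(g)\|_\infty<\varepsilon_0$, then $\tau(g)=0$ and hence $\chi(g)=0$. So $\chi(H_0)$ is a discrete subgroup of $\mathbb R^k$. ∎

### Proof of Theorem B

Let $X$ be the graph and $n=\dim E(X)$. Every $0$-cross is an $L$-cross for some $L>0$. By Lemma 6.1, the $0$-crosses in $X$ therefore have size at most $n$. If $H$ has no Schottky pair, then $N$ is strongly elementary by Theorem 5.1. By Lemma 6.2, it suffices to verify $(*)$ in $E(X)$ with $\varepsilon_0=1/(4n+4)$.

Let $\phi\in E(X)$. We claim that the numbers $\pm\phi(z)$, $z\in X$, take at most $2n+2$ values modulo $1$.

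Otherwise there are vertices $z_1,\dots,z_{n+1}$ for which the $2n+2$ classes $\theta_{\pm i}=\pm\phi(z_i)\in\mathbb R/\mathbb Z$ are distinct. Choose $\eta>0$ such that their mutual distances exceed $5\eta$. By extremality, there are vertices $z_{-i}$ with
$$0\le\phi(z_i)+\phi(z_{-i})-d(z_i,z_{-i})<\eta.$$
Distances in $X$ are integers, so $\phi(z_i)$ is within $\eta$ of $\theta_i$ modulo $1$ for every index $i$, positive or negative. For $j\ne-i$, the nonnegative number $\phi(z_i)+\phi(z_j)-d(z_i,z_j)$ is within $2\eta$ of $\theta_i-\theta_{-j}$ modulo $1$. It therefore exceeds $3\eta$. The weights $\phi(z_i)-\eta$ then define a $0$-cross of size $n+1$. This contradiction proves the claim.

By the claim, there are arbitrarily large $t$ at distance at least $\varepsilon_0$ from every value of $\phi$. Choose one for which $B=\{z\in X:\phi(z)\le t\}$ is nonempty. The set $B$ has diameter at most $2t$. Every automorphism $s$ with $\|s\phi-\phi\|_\infty<\varepsilon_0$ preserves $B$. This proves $(*)$. ∎

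### Proof of Theorem A

Let $G$ act properly on the injective space $E$, with every point within distance $R$ of $Go$. Injective spaces are geodesic. By the Švarc–Milnor lemma, $G$ is finitely generated and the orbit map is a quasi-isometry. In particular,
$$V(t)=\#\{g\in G:N(g)\le t\}$$
is finite and grows at most exponentially.

**The index is finite.** Let $L=2R+1$, and suppose that $E$ has an $L$-cross of size $k$. The $2^k$ vertices of the cube given by Lemma 6.1 are at mutual distance $L$. Choose an orbit point within distance $R$ of each vertex. These orbit points are distinct and at mutual distance at most $L+2R$. Hence $2^k\le V(L+2R)$.

Let $H\le G$. A Schottky pair in $H$ generates a free group that is quasi-isometrically embedded in $G$. Suppose that there is none. By Theorem 5.1, there are a finite-index subgroup $H_0\le H$ and thin gauges $\nu_i\le N$ on $H_0$ with $N\preceq\max_i\nu_i$.

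**The group $H_0$ is amenable.** Let $S\subset H_0$ be finite, nonempty and symmetric, and let $(w_l)$ be the simple random walk on $\Gamma=\langle S\rangle$. By Kingman's subadditive ergodic theorem, $\nu_i(w_l)/l$ converges in $L^1$ to a constant. This constant is zero, because
$$2\,\mathbb E\,\nu_i(w_l)=\mathbb E\,[\nu_i(w_l)+\nu_i(w_l^{-1})]$$
is bounded. Hence $\mathbb E\max_i\nu_i(w_l)=o(l)$. Domination, applied with the alphabet $S^l$ and $\varepsilon=1$, gives
$$\lim_{j\to\infty}\frac{\mathbb E\,N(w_j)}j\le\frac{\mathbb E\max_i\nu_i(w_l)+1}{l}\qquad\text{for every }l.$$
So $\mathbb E\,N(w_j)=o(j)$.

If $\Gamma$ were not amenable, Kesten's theorem would give $\rho<1$ with $\mathbb P(w_j=g)\le\rho^j$ for all $g$ and $j$. For small $\eta>0$ we would then have
$$\mathbb P(N(w_j)\le\eta j)\le\rho^j\,V(\eta j)\longrightarrow0,$$
a contradiction. So every finitely generated subgroup of $H_0$ is amenable, and hence so is $H_0$.

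**The group $H_0$ is virtually abelian.** Fix a left-invariant mean on $H_0$. Let $\chi_i(g)$ be the mean of the bounded function $x\mapsto\nu_i(gx)-\nu_i(x)$. Then $\chi_i$ is a homomorphism and $\chi_i\le\nu_i$. So $\nu_i\preceq\chi_i$, and therefore $N\preceq\max_i\chi_i$.

We verify $(*)$ with $\varepsilon_0=1/K$, where $K=V(2R+1)$. For each $x\in E$, at most $K$ elements of $G$ move $x$ by at most $1$. Suppose that every element of a finite set $S$ moves $x$ by less than $1/K$. We may assume that $S$ is symmetric and contains $1$. Then $|S^K|\le K$, so $S^j=S^{j+1}$ for some $j<K$. Hence $\langle S\rangle$ has order at most $K$.

Lemma 6.2 now gives $\chi(H_0)\cong\mathbb Z^d$. Its proof shows that every finite subset of $\ker\chi$ moves some point by less than $1/K$. So all finitely generated subgroups of $\ker\chi$ have order at most $K$, and $\ker\chi$ is finite.

Thus $H_0$ has a finite normal subgroup with quotient $\mathbb Z^d$. Such a group is virtually $\mathbb Z^d$, and hence so is $H$. ∎

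## References

- [AMS] H. Abels, G. Margulis, G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).
- [CCGHO] J. Chalopin, V. Chepoi, A. Genevois, H. Hirai, D. Osajda, *Helly groups*, Geom. Topol. 29 (2025), 1–70.
- [CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).
- [DHS] M. Durham, M. Hagen, A. Sisto, *Boundaries and automorphisms of hierarchically hyperbolic spaces*, Geom. Topol. 21 (2017); correction, 24 (2020).
- [Dr] A. Dress, *Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups*, Adv. Math. 53 (1984).
- [DSS] M. Develin, F. Santos, B. Sturmfels, *On the rank of a tropical matrix*, in Combinatorial and Computational Geometry, MSRI Publ. 52 (2005).
- [Fi] E. Fioravanti, *The Tits alternative for finite rank median spaces*, arXiv:1708.01215.
- [Fu] H. Furstenberg, *Noncommuting random products*, Trans. Amer. Math. Soc. 108 (1963).
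- [GM] I. Goldsheid, G. Margulis, *Lyapunov indices of a product of random matrices*, Russian Math. Surveys 44 (1989).
- [Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, MSRI Publ. 8 (1987).
- [Ha] T. Haettel, *Automorphisms and subdivisions of Helly graphs*, arXiv:2307.00401.
- [HHP] T. Haettel, N. Hoda, H. Petyt, *Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity*, Geom. Topol. 27 (2023).
- [HIJKW] J. Hou, H. Izeki, R. Ji, A. Karlsson, Y. Wu, *Torsion subgroups and fixed-point rigidity in CAT(0) geometry*, arXiv:2603.26158.
- [HO] T. Haettel, D. Osajda, *Locally elliptic actions, torsion groups, and nonpositively curved spaces*, arXiv:2110.12431.
- [HuO] J. Huang, D. Osajda, *Helly meets Garside and Artin*, Invent. Math. 225 (2021), 395–426.
- [JL] M. Jørgensen, U. Lang, *A combinatorial higher-rank hyperbolicity condition*, arXiv:2206.08153.
- [La] U. Lang, *Injective hulls of certain discrete metric spaces and groups*, J. Topol. Anal. 5 (2013).
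- [MP] A. Martin, P. Przytycki, *Tits alternative for Artin groups of type FC*, arXiv:1906.07393.
- [OP] D. Osajda, P. Przytycki, *Tits alternative for 2-dimensional CAT(0) complexes*, Forum Math. Pi 10 (2022).
- [SW] M. Sageev, D. Wise, *The Tits alternative for CAT(0) cubical complexes*, Bull. London Math. Soc. 37 (2005).
- [Ti] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
- [Va] M. Valiunas, *Abelian subgroups of Helly groups*, arXiv:2210.11148.
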